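# The Brjuno condition is necessary for the persistence of invariant circles of analytic twist maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the invariant circle of rotation number ω of the integrable twist map survives all small real-analytic perturbations if and only if ω is a Brjuno number. If ω is not Brjuno, a trigonometric polynomial that is arbitrarily small on an arbitrarily wide strip leaves no invariant circle of rotation number ω, of any regularity. This closes the gap between the KAM theorem and Forni's 1994 destruction theorem. We also prove a quantitative version, a version for quasi-periodic circles of general analytic twist maps, and a version for Hamiltonian flows. Finally, we determine the exact arithmetic condition in every Gevrey class.

## 1. Introduction

For a real 1-periodic function $V$, consider the twist map
$$F_V(x,y)=(x+y+V'(x),\ y+V'(x))$$
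of $\mathbb T\times\mathbb R$, where $\mathbb T=\mathbb R/\mathbb Z$. An *invariant circle* is an invariant, homotopically nontrivial Jordan curve. By Birkhoff's theorem it is a Lipschitz graph [H, Ch. I].

Let $S_\rho=\{|\operatorname{Im}z|<\rho\}$, and let $\|\cdot\|_\rho$ be the supremum norm of holomorphic functions on $S_\rho$. Throughout, $\omega=[a_0;a_1,a_2,\dots]$ is irrational, its convergents are $p_n/q_n$, and
$$B(\omega)=\sum_{n\ge0}\frac{\log q_{n+1}}{q_n}.$$
The number ω is *Brjuno* if $B(\omega)<\infty$.

### Previous results

In the $C^\infty$ category the persistence problem is settled. Diophantine circles persist by Moser's theorem, and Liouville circles can be destroyed (Mather [M]). Wang [W] destroyed circles by Gevrey perturbations that are small in a $C^r$ norm.

In the analytic category the best known results are the following.

* If $B(\omega)<\infty$, the circle persists (Rüssmann [R]; Gentile [G] for twist maps).
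* If $\limsup q_n^{-1}\log q_{n+1}>0$, it can be destroyed (Forni [F]; Bessi [Be] for flows).
* If $B(\omega)=\infty$, the analytic *conjugacy to a rotation* can be destroyed (Bounemoura [B1], using Yoccoz's theorem). In these examples the invariant circle survives and is analytic.

This leaves open whether the circle itself persists when $B(\omega)=\infty$ but $\log q_{n+1}=o(q_n)$, for example when $\log q_{n+1}\sim q_n/n$. The problem is posed in [B1, Question 1].

There is a similar gap in the Gevrey class of exponent $\alpha>1$. Bounemoura and Féjoz [BF] proved persistence when $\sum q_n^{-1/\alpha}\log q_{n+1}<\infty$, and destruction (for flows) when the terms of this series do not tend to zero. Li, Liu and Wang [LLW] go beyond the summability condition for special families of perturbations. Bounemoura [B2] closed the corresponding gap for the linearization of vector fields on tori.

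### New results

**Theorem A.** *Let $B(\omega)=\infty$. For all $\rho,\varepsilon>0$ there is a trigonometric polynomial $V$ with $\|V\|_\rho<\varepsilon$ such that $F_V$ has no invariant circle of rotation number ω.*

*Consequently, for any irrational ω and any fixed $\rho>0$, the circle persists under all perturbations that are sufficiently small on $S_\rho$ if and only if $B(\omega)<\infty$.*

The Brjuno sum also measures how much analyticity is needed. Let $\rho_c(\omega)$ be the infimum of those ρ for which $F_V$ has an invariant circle of rotation number ω whenever $\|V\|_\rho\le1$.

**Theorem B.** *There is an absolute constant $C$ such that*
$$\tfrac1{120}B(\omega)-C\le\rho_c(\omega)\le120\,B(\omega)+C .$$

The destruction does not require integrability. Call $h\in C^2(\mathbb R^2)$ *$b$-admissible* if $h(x+1,x'+1)=h(x,x')$, its second derivatives are bounded by $b$, and $h_{12}\le-1/b$. Such an $h$ generates a twist map through $y=-h_1(x,x')$, $y'=h_2(x,x')$. We write $h+V$ for $h(x,x')+V(x)$. Thus $F_V$ is generated by $\frac12(x'-x)^2+V$.

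**Theorem C.** *Let $h$ be admissible and $B(\omega)=\infty$. Suppose $h$ has an invariant circle whose dynamics $x\mapsto f_0(x)$ is analytically conjugate to $x\mapsto x+\omega$, and that $h$ is analytic near the graph of $f_0$. Then there are $\rho>0$ and potentials $V_n$ with $\|V_n\|_\rho\to0$ such that $h+V_n$ has no invariant circle of rotation number ω.*

**Corollary D.** *Let $B(\omega)=\infty$. There are a neighbourhood $U\subset\mathbb R^2$ of $(\omega,1)$ and real-analytic Hamiltonians $H_n(\theta,I)$ with the following properties. They converge to $\frac12|I|^2$ uniformly on a complex neighbourhood of $\mathbb T^2\times U$, and no $H_n$ has an invariant continuous graph $\mathbb T^2\to U$ whose orbits have asymptotic direction $(\omega,1)$.*

For $\alpha>1$ put $|V|_{\alpha,\rho}=\sum_k|\hat V_k|e^{\rho|k|^{1/\alpha}}$. The Gevrey-α functions are those for which this norm is finite for some $\rho>0$.

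**Theorem E.** *For $\alpha>1$ the following are equivalent.*

1. *For every $\rho>0$, the map $F_V$ has an invariant circle of rotation number ω whenever $|V|_{\alpha,\rho}$ is sufficiently small.*
2. *$\log q_{n+1}=o(q_n^{1/\alpha})$.*

So the condition for solving the linearized equation is the exact one for every $\alpha>1$, and it is insufficient for $\alpha=1$. We make no claim about the particular family $V=k\cos2\pi x$, or about three or more degrees of freedom.

### Strategy

Mather, Forni and Wang perturb in two steps. They first make a periodic orbit of type $p_m/q_m$ hyperbolic, and then add a bump in a gap of a heteroclinic orbit. The second step works when the hyperbolicity is at least a small negative power of $q_{m+1}$. A single analytic Fourier mode only produces hyperbolicity $e^{-cq_m}$, and this leads to Forni's condition.

We produce much stronger hyperbolicity by accumulating the effects of all the earlier resonances. This is done in dimension one, by a quasiconformal version of Yoccoz's inverse renormalization [Y1, Y2] (Section 2). Herman's formula [H] realizes the resulting circle map inside a twist map. Section 3 supplies the bump, and Section 4 combines the two. Section 5 proves the persistence statements.

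The letters $C,c$ denote positive constants that may change from line to line. They are absolute unless stated otherwise.

## 2. Strongly resonant circle maps close to rotations

Let $T(z)=z+1$. A *circle map* is an increasing homeomorphism of $\mathbb R$ commuting with $T$. Let $\mathcal U(\Delta)$ be the set of circle maps that extend to injective holomorphic maps on $S_\Delta$.

**Definition.** Let $p/q$ be in lowest terms. A circle diffeomorphism $f$ is *$M$-resonant of type $p/q$* if $R=f^q-p$ and its fixed point set $Z$ satisfy:

* **(R1)** $q\le M$, and $(f^k)'\le M$ for $|k|\le q$;
* **(R2)** $R-\mathrm{id}$ takes both signs, and distinct points of $Z$ are at least $1/M$ apart;
* **(R3)** $|R^{\pm1}(x)-x|\ge\operatorname{dist}(x,Z)/M$ for all $x$.

These properties remain true when $M$ is increased. The basic example is
$$g_\lambda(x)=x+\frac{\lambda}{2\pi}\sin2\pi x,\qquad \lambda=\tfrac12e^{-2\pi\Delta}.\tag{2.1}$$
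It belongs to $\mathcal U(\Delta)$, since $|g_\lambda'-1|\le\frac12$ on $S_\Delta$. It is $(4/\lambda)$-resonant of type $0/1$.

**Proposition 1.** *There is an absolute constant $C_*$ with the following property. If $D\ge1$ and $B(\omega)>120D+C_*$, then there are an index $m$ with $Q:=q_{m+1}\ge e^{120D}$ and a map $f\in\mathcal U(D)$ that is $Q^{1/15}$-resonant of type $p_m/q_m$.*

We begin with a standard estimate.

**Lemma 2.** *There is $C_0$ such that, if $G\in\mathcal U(\Delta)$ has rotation number β and $\Delta>C_0$, then $G^{\pm1}$ are holomorphic on $S_{\Delta-C_0}$ and satisfy there*
$$|G^{\pm1}(z)-z\mp\beta|+|(G^{\pm1})'(z)-1|\le Ce^{-2\pi(\Delta-|\operatorname{Im}z|)}\le\tfrac12 .$$

*Proof.* Bieberbach's inequality gives $|G''/G'|\le8$ on $S_{\Delta-1/2}$. So for $k\ne0$ the $k$-th Fourier coefficient of the periodic function $\log G'$ is $O(e^{-2\pi|k|(\Delta-1/2)})$. Since $\log G'$ vanishes at a real point, the estimate for $G'$ follows. Since $G-\mathrm{id}-\beta$ also vanishes at a real point, integration gives the estimate for $G$. Rouché's theorem gives the inverse. ∎

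### One step of inverse renormalization

**Lemma 3.** *There is an absolute constant $A>C_0$ with the following property. Let $G\in\mathcal U(\Delta)$ have rotation number $\beta\ge1$, and let $\Delta\ge2A\beta$. Put*
$$\Delta'=\frac\Delta\beta+\frac{\log\beta}{2\pi}-A .$$
*Then there are $F\in\mathcal U(\Delta')$ and an increasing analytic diffeomorphism Λ of $\mathbb R$ such that*
$$\Lambda(0)=0,\qquad\Lambda\circ T=F\circ\Lambda,\qquad\Lambda\circ G=T\circ\Lambda,$$
*and $c/\beta\le\Lambda'\le C/\beta$ on $[-4\beta,4\beta]$.*

*Proof.* Put $y=\Delta-A_1$. The absolute constant $A_1$ is fixed in Step 1, and $A$ is chosen afterwards. We may therefore assume that $y/\beta$ exceeds any prescribed absolute constant, and in particular that $y\ge20\beta$.

**Step 1: a smooth conjugacy of $G$ to a translation.** Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to 0 on $(-\infty,\frac13]$ and to 1 on $[\frac23,\infty)$. Define
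$$\Phi(t)=t+\chi(\operatorname{Re}t)\,\big(G(t-\beta)-t\big)\qquad(0\le\operatorname{Re}t\le\beta),$$
and extend Φ by the rule $\Phi(t+\beta)=G(\Phi(t))$. The pieces fit together smoothly.

On the rectangle $|\operatorname{Re}t|<10\beta$, $|\operatorname{Im}t|<y+10$, at most ten iterates of $G^{\pm1}$ are involved. By Lemma 2 we can fix $A_1$ so that, on this rectangle,
$$|\Phi(t)-t|+\|d\Phi(t)-I\|\le\tfrac1{100}e^{-2\pi(y+10-|\operatorname{Im}t|)}.\tag{2.2}$$
Thus Φ is injective there. The extension rule also makes Φ a diffeomorphism of the whole real line.

Let μ be the Beltrami coefficient of Φ, and put $E=\Phi^{-1}\circ T\circ\Phi$. The coefficient μ is β-periodic because $G$ is holomorphic. The map $E$ commutes with $t\mapsto t+\beta$ because $G$ commutes with $T$. So both extend by periodicity to $S_{y+5}$.

On this strip $E$ preserves the complex structure μ, and $|E-T|$ and $\|dE-I\|$ are at most $\frac1{10}$. Moreover, $\Phi(t)=G(t-\beta)$ for $\frac23\le\operatorname{Re}t\le\beta+\frac13$. Hence
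$$E=T\quad\text{and}\quad\mu=0\qquad\text{where }\operatorname{dist}(\operatorname{Re}t,\beta\mathbb Z)>\tfrac23.\tag{2.3}$$

**Step 2: extension.** On $|\operatorname{Im}t|\ge y$, redefine $E=T$ and $\mu=0$. Let $\mathcal B$ be the union of the closed squares of side 6, with sides parallel to the axes, centred at the points of $\pm iy+\beta\mathbb Z$. By (2.3), all discontinuities of $E$ lie at distance more than 2 from $\mathbb C\setminus\mathcal B$. On $\mathbb C\setminus\mathcal B$ the map $E$ has three properties.

* It is injective. Two points with the same image are within $\frac15$ of each other, and $\|dE-I\|\le\frac1{10}$ on the segment joining them.
* It preserves μ. Either $|\operatorname{Im}t|<y-3$ and Step 1 applies, or $E=T$ near $t$ and μ vanishes near $t$ and $t+1$.
* It omits the values $\pm iy+\beta\mathbb Z$, because it moves points by less than 2.

**Step 3: a Möbius coordinate.** Set
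$$a=e^{-2\pi y/\beta},\qquad w=e^{2\pi it/\beta},\qquad\zeta=\frac{w-a}{1-aw}.$$
The coordinate ζ identifies $(\mathbb C/\beta\mathbb Z)\cup\{\pm i\infty\}$ with the Riemann sphere. It sends $\mathbb R$ to the unit circle, and $iy,0,-iy$ to $0,1,\infty$.

If $\operatorname{Im}t\ge0$, $|\operatorname{Re}t|\le3$ and $d=|y-\operatorname{Im}t|$, then
$$|\zeta|\le2a\,\big|e^{2\pi i(t-iy)/\beta}-1\big|\le2a\,\frac{2\pi(3+d)}\beta\,e^{2\pi d}\le C\frac a\beta\,e^{4\pi d}.\tag{2.4}$$
The factor $1/\beta$ here is the source of the term $\log\beta$ in $\Delta'$.

Let $r=C'a/\beta$, with $C'$ a sufficiently large absolute constant. For $A$ large we have $r<1/30$. By (2.4), the upper squares lie in $|\zeta|<r$. By symmetry, the lower squares lie in $|\zeta|>1/r$. Near $w=0$ and $w=\infty$, the map $E$ is a rotation in $w$. Therefore $E$ induces a smooth, injective, μ-preserving map
$$\{r<|\zeta|<1/r\}\longrightarrow\mathbb C^* .$$
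By (2.2), $|\mu|\le\frac12e^{-2\pi d}$ on the support of μ in the upper half-plane. Together with (2.3) and (2.4), this gives
$$|\mu|\le\tfrac12\,(r/|\zeta|)^{1/2}\qquad(r<|\zeta|<1).\tag{2.5}$$

**Step 4: straightening.** By the measurable Riemann mapping theorem, there is a unique quasiconformal homeomorphism Ψ of the ζ-sphere that straightens μ and fixes $0,1,\infty$. By uniqueness it commutes with reflection in the unit circle.

Normalize moduli so that $\{r<|\zeta|<1\}$ has modulus $\log(1/r)$, and cut this annulus into thin round annuli. A map with $|\mu|\le k$ multiplies moduli by at least $1-2k$, and moduli are superadditive. So by (2.5), the image of the whole annulus has modulus at least
$$\int_r^1\big(1-(r/s)^{1/2}\big)\frac{ds}s\ge\log\frac1r-2 .$$
Grötzsch's bound states that a ring domain in the unit disc separating $\{0,z\}$ from the unit circle has modulus at most $\log(4/|z|)$ [LV, Ch. II]. Hence $|\Psi|\le4e^2r<30r$ on $|\zeta|\le r$.

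It follows that $\Psi E\Psi^{-1}$ is holomorphic and injective on $\{30r<|\zeta|<1/(30r)\}$, with values in $\mathbb C^*$. It restricts to an orientation-preserving homeomorphism of the unit circle. Its lifts under $z\mapsto e^{2\pi iz}$ are therefore injective on the strip of half-width
$$\frac1{2\pi}\log\frac1{30r}=\frac y\beta+\frac{\log\beta}{2\pi}-C .$$
For $A$ large, this is at least $\Delta'$.

**Step 5: the conjugacy.** Define Θ on $S_y$ by $e^{2\pi i\Theta(t)}=\Psi(\zeta(t))$ and $\Theta(0)=0$. Then $\Theta(t+\beta)=\Theta(t)+1$, and Θ is injective. On $\mathbb R$ put
$$F=\Theta E\Theta^{-1},\qquad\Lambda=\Theta\Phi^{-1}.$$
Step 4 shows that $F\in\mathcal U(\Delta')$. The two conjugacy relations hold by construction.

The maps Θ and Φ have the same Beltrami coefficient, so Λ is holomorphic and injective on the disc $|t|<8\beta$. The relation $\Lambda G=T\Lambda$ then makes it an analytic diffeomorphism of $\mathbb R$. Finally, $\Lambda(G(0))-\Lambda(0)=1$ and $|G(0)-\beta|\le\frac1{100}$. Koebe's distortion theorem gives the bounds on $\Lambda'$. ∎

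**Lemma 4.** *In Lemma 3, suppose $G$ is $M$-resonant of type $\beta=q/p$. Then $F$ is $C\beta M$-resonant of type $p/q$.*

*Proof.* Put $R_G=G^p-q$ and $R_F=F^q-p$. The conjugacy relations give $R_F=\Lambda R_G^{-1}\Lambda^{-1}$.

By periodicity it suffices to check (R2) and (R3) at points $\Lambda(t)$ with $t\in[0,G(0)]$. The points $R_G^{\pm1}(t)$ and the neighbouring fixed points of $R_G$ are within distance 1 of $t$. They therefore lie in $[-4\beta,4\beta]$, and the bounds on $\Lambda'$ give (R2) and (R3).

For (R1), first note that $q=\beta p\le\beta M$. Let $x\in[0,1)$, $|k|\le q$ and $l=\lfloor F^k(x)\rfloor$. Since $F$ has rotation number $p/q$, we have $|l|\le p+1$. Now
$$F^k-l=\Lambda\,T^kG^{-l}\Lambda^{-1},$$
and both $x$ and $F^k(x)-l$ lie in $\Lambda([0,G(0)])$. Hence $(F^k)'(x)\le C\sup(G^{-l})'\le2CM$, where Lemma 2 bounds the possible extra iterate. ∎

### Proof of Proposition 1

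Adding an integer to a map preserves both $\mathcal U(\Delta)$ and the resonance constant. We may therefore assume $a_0=0$.

**Choice of $m$.** Let $\kappa=1/120$, and let $L\ge3A$ be an absolute constant fixed below. Put $\bar q_0=1$ and $\bar q_i=q_{i-1}$ for $i\ge1$. Define
$$\ell_i=\frac{\log a_{i+1}}{q_i},\qquad d_i=\kappa\ell_i-\frac L{\sqrt{\bar q_i}} .$$
Since $q_{i+1}\le2a_{i+1}q_i$ and $q_{i+2}\ge2q_i$, we have $\sum d_i\ge\kappa B(\omega)-CL$. This exceeds $D$ if $C_*$ is large.

Let $m$ be the **first** index with $d_0+\dots+d_m>D$. Then
$$\sum_{i=j}^md_i>0\qquad(0\le j\le m).\tag{2.6}$$
The case $j=m$, together with $\sum_{i\le m}\ell_i\le\log(a_1\cdots a_{m+1})\le\log Q$, gives
$$\kappa\log Q\ge L\sqrt{q_m},\qquad\kappa\log Q\ge D.\tag{2.7}$$

**The widths.** For $0\le j<m$ let $\beta_j=[a_{j+1};a_{j+2},\dots,a_m]$. For $0\le j\le m$ let $P_j=(\beta_0\cdots\beta_{j-1})^{-1}$. The usual continued fraction identities give $1/P_m=q_m$, and $1/P_j=q_j+q_{j-1}/\beta_j$ for $j<m$, where $q_{-1}=0$. Thus $1/(2q_j)\le P_j\le1/q_j$.

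Define
$$\Delta_m=\kappa\log a_{m+1},\qquad\Delta_j=\frac{\Delta_{j+1}}{\beta_j}+\frac{\log\beta_j}{2\pi}-A\quad(j<m).$$
Then $P_m\Delta_m=\kappa\ell_m$. Since $\kappa<1/(4\pi)$, we also have
$$P_j\Delta_j\ge P_{j+1}\Delta_{j+1}+\kappa\ell_j-A/q_j .$$
Summing gives
$$P_j\Delta_j\ge\sum_{i=j}^m\Big(d_i+\frac{L-A}{\sqrt{\bar q_i}}\Big).$$
For $j=0$ this yields $\Delta_0>D$. For $j\ge1$, (2.6) yields $P_j\Delta_j\ge2A/q_{j-1}\ge2AP_{j-1}$, that is,
$$\Delta_j\ge2A\beta_{j-1}.\tag{2.8}$$

**The maps.** Let $f_m$ be the map (2.1) with $\Delta=\Delta_m$. Given $f_j\in\mathcal U(\Delta_j)$, apply Lemma 3 to $G=f_j+a_j$, and call the result $f_{j-1}$. Inductively $G$ has rotation number $\beta_{j-1}$, so (2.8) permits each step.

We obtain $f=f_0\in\mathcal U(D)$. By Lemma 4 it is resonant of type $p_m/q_m$, with constant
$$8\,a_{m+1}^{2\pi\kappa}\,C^mq_m\le Q^{2\pi\kappa}e^{C'\sqrt{q_m}} .$$
Here $C'$ is absolute and independent of $L$, because $m\le C(1+\log q_m)$. Fix $L\ge C'$. By (2.7), the resonance constant is at most $Q^{(2\pi+1)\kappa}\le Q^{1/15}$, and $Q\ge e^{120D}$. ∎

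## 3. Destroying circles next to a resonant circle

In this section constants may depend on $b$.

**Proposition 5.** *Let $M\ge M_0(b)$ be an integer. Suppose a $b$-admissible $h$ has an invariant circle whose dynamics $f$ is $M$-resonant of type $p/q$, and that*
$$0<|q\omega-p|\le M^{-13}.$$
*Then there is a trigonometric polynomial $W$ of degree at most $M^7$, with*
$$\|W\|_\rho\le\exp(2\pi\rho M^7-M^8)\qquad\text{for all }\rho>0,$$
*such that $h+W$ has no invariant circle of rotation number ω.*

A circle map $g$ is the dynamics of an invariant circle of $h$ exactly when
$$h_1(x,g(x))+h_2(g^{-1}(x),x)=0.\tag{3.1}$$
The circle is then the graph of $\gamma(x)=h_2(g^{-1}(x),x)$.

**Lemma 6.** *In this situation $g^{\pm1}$ are $2b^2$-Lipschitz. If $S'=\gamma$, then for a suitable constant $c_0$ the function $H(x,x')=h(x,x')+S(x)-S(x')-c_0$ satisfies*
$$c\,(x'-g(x))^2\le H(x,x')\le C\,(x'-g(x))^2 .$$

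*Proof.* Subtracting (3.1) at two points $x<\tilde x$ gives
$$g(\tilde x)-g(x)+g^{-1}(\tilde x)-g^{-1}(x)\le2b^2(\tilde x-x).$$
Both partial derivatives of $H$ vanish on the Lipschitz graph of $g$. So we can choose $c_0$ to make $H$ vanish there. Finally,
$$H_2(x,x')=\int_x^{g^{-1}(x')}-h_{12}(s,x')\,ds$$
has the sign of $x'-g(x)$ and comparable size. Integrate in $x'$. ∎

*Proof of Proposition 5.* After the reflection $x\mapsto-x$ if necessary, assume $q\omega-p>0$.

**The perturbation.** By (R2) there is a component $I=(z_-,z_+)$ of $\mathbb R\setminus Z$ on which $R>\mathrm{id}$. Let $x_*$ be its midpoint. By (R2) and (R3), the interval $J=(x_*,R(x_*))\subset I$ has length at least $1/(2M^2)$.

The full orbit $O=\{f^k(x_*)+l:k,l\in\mathbb Z\}$ misses $J$. Indeed, if $f^k(x_*)+l\in I$, then $f^k+l$ preserves $I$ and fixes $z_-$. This forces $kp/q+l=0$, so $f^k+l$ is a power of $R$.

The midpoint ξ of $J$ is therefore at distance at least $1/(4M^2)$ from $O\cup Z$. Put $\eta=e^{-M^8}$ and
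$$W(x)=\eta\,\big(\cos^2\pi(x-\xi)\big)^{M^6}\prod_{z\in Z\cap[0,1)}\sin^2\pi(x-z).$$
The product has at most $M$ factors, which gives the stated bounds on the degree and the norm. Using $|\sin\pi s|\ge2\operatorname{dist}(s,\mathbb Z)$, we obtain for large $M$
$$W\ge0,\qquad W|_Z=0,\qquad W|_O\le\eta e^{-M^2/4},\qquad W(\xi)\ge\eta(2M^2)^{-2M}\ge\eta e^{-M^2/8}.\tag{3.2}$$
Also $|W''|\le1$, so $h+W$ is $(b+1)$-admissible.

**An action identity.** Suppose that $h+W$ has an invariant circle of rotation number ω, with dynamics $g$. Put $R_g=g^q-p$. Its rotation number is positive, so $R_g>\mathrm{id}$.

Let $H$ and $K$ be the functions that Lemma 6 associates with $(h,f)$ and $(h+W,g)$ respectively. Then
$$K(x,x')=H(x,x')+W(x)+u(x)-u(x')+c_1,$$
where $u(x+1)=u(x)+c_2$ and $c_1,c_2$ are real numbers. Moreover $|u'|\le b\sup|g^{-1}-f^{-1}|\le3b$.

Put $\mathcal E=qc_1-pc_2$. For any chain $y_0,\dots,y_{nq}$, summing over $0\le i<nq$ gives
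$$\sum K(y_i,y_{i+1})=\sum H(y_i,y_{i+1})+\sum W(y_i)+u(y_0)-u(y_{nq}-np)+n\mathcal E.\tag{3.3}$$
We apply this identity to four chains.

**Step 1: a periodic orbit of $f$.** Take $z\in Z$, $y_i=f^i(z)$ and $n=1$. Then
$$\mathcal E=\sum K(y_i,y_{i+1})\ge c\sum(y_{i+1}-g(y_i))^2 .$$
Since $g$ is Lipschitz, it follows that
$$0<R_g(z)-z\le C^q\sqrt{\mathcal E}\qquad(z\in Z).\tag{3.4}$$
In particular $\mathcal E>0$.

**Step 2: a closed-up orbit of $g$.** Given $x$, take $y_i=g^i(x)$ for $i<q$, and $y_q=x+p$. Only the last $K$-term can be nonzero, so
$$C\,(R_g(x)-x)^2\ge\mathcal E+c\sum(y_{i+1}-f(y_i))^2 .$$
On the other hand, (R3), telescoping with (R1), and the Cauchy–Schwarz inequality give
$$\frac{\operatorname{dist}(x,Z)}M\le|f^q(y_0)-y_q|\le M\sum|y_{i+1}-f(y_i)|\le M^{3/2}\Big(\sum(y_{i+1}-f(y_i))^2\Big)^{1/2}.$$
Hence, for large $M$,
$$R_g(x)-x\ge M^{-3}\big(\sqrt{\mathcal E}+\operatorname{dist}(x,Z)\big).\tag{3.5}$$

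This forces $\mathcal E$ to be very small. The rotation number of $R_g$ is at most $M^{-13}$, so the $M^{13}$ points $R_g^k(0)$ with $0\le k<M^{13}$ all lie in $[0,1)$. Split $[0,1)$ into the sets
$$X_0=\{\operatorname{dist}(\cdot,Z)\le\sqrt{\mathcal E}\},\qquad X_j=\{2^{j-1}\sqrt{\mathcal E}<\operatorname{dist}(\cdot,Z)\le2^j\sqrt{\mathcal E}\}\quad(j\ge1).$$
Each $X_j$ is covered by $CM$ intervals of length $2^j\sqrt{\mathcal E}$. By (3.5), each $X_j$ therefore contains at most $CM^4$ of our points. At most $C(1+\log^+(1/\mathcal E))$ of the sets are nonempty. Thus $M^{13}\le CM^4(1+\log^+(1/\mathcal E))$. Together with (3.4) and $q\le M$, this gives
$$\mathcal E\le e^{-cM^9},\qquad R_g(z_\pm)-z_\pm\le e^{-cM^9}.\tag{3.6}$$

**Step 3: the orbit of $g$ through ξ.** The $R_g$-orbit of ξ has a point $x_\pm$ in each of the intervals $[z_\pm,R_g(z_\pm))$, and $x_-\le\xi<x_+$. Write $x_+=R_g^n(x_-)$, and apply (3.3) to $y_i=g^i(x_-)$.

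The left side vanishes. The terms $H$, $W$ and $\mathcal E$ are nonnegative, and the chain passes through ξ modulo 1. Therefore $u(x_+)-u(x_-)\ge W(\xi)$. By (3.2) and (3.6),
$$u(z_+)-u(z_-)\ge\eta e^{-M^2/8}-e^{-cM^9}.\tag{3.7}$$

**Step 4: the orbit of $f$ through $x_*$.** Let $N=M^{10}$. Since $x_*$ is the midpoint of $I$, (R3) gives
$$|R^{\pm N}(x_*)-z_\pm|\le(1-1/M)^N\le e^{-M^9}.$$
Apply (3.3) to the $f$-orbit starting at $R^{-N}(x_*)$, with $n=2N$. The $H$-terms vanish, the left side is nonnegative, and the chain lies in $O$. By (3.2) and (3.6),
$$u(z_+)-u(z_-)\le2M^{11}\eta e^{-M^2/4}+e^{-cM^9}.\tag{3.8}$$

Since $\eta=e^{-M^8}$, the inequalities (3.7) and (3.8) contradict each other for large $M$. ∎

## 4. Proofs of the destruction statements

Given an admissible $h$ and an analytic circle diffeomorphism $f$, define $V_f$ by
$$V_f'(x)=-h_1(x,f(x))-h_2(f^{-1}(x),x),\qquad\int_0^1V_f=0 .$$
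A change of variables shows that the right side has mean $-\int_0^1\frac d{dx}h(x,f(x))\,dx=0$. Thus $V_f$ is periodic. By (3.1), $h+V_f$ has an invariant circle with dynamics $f$. For $h=\frac12(x'-x)^2$ this is Herman's formula
$$V_f'=f+f^{-1}-2\,\mathrm{id}.$$

### Theorem A and the lower bound in Theorem B

We prove the following statement, which contains the lower bound in Theorem B and the destruction part of Theorem A.

> If $\rho>0$, $0<\varepsilon\le1$ and $B(\omega)>120(\rho+\log(1/\varepsilon))+C$, then some trigonometric polynomial $V$ with $\|V\|_\rho<\varepsilon$ leaves no invariant circle of rotation number ω.

Let $D=\rho+\log(1/\varepsilon)+C_1$, where $C_1$ is a large absolute constant. Take $f$, $p/q=p_m/q_m$ and $Q$ from Proposition 1.

Lemma 2 gives $\|V_f'\|_{\rho+1}\le\varepsilon/4$. Hence $|V_f''|\le1$ on $\mathbb R$. Also $\|V_f\|_{\rho+1}\le\varepsilon/4$, because $V_f$ has mean zero on each horizontal line.

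Put $M=\lfloor Q^{1/13}\rfloor$. Since $Q\ge e^{120D}$, we have $M\ge Q^{1/15}\ge e^{8D}$. Also $0<|q\omega-p|<1/Q\le M^{-13}$. So Proposition 5 applies to $\frac12(x'-x)^2+V_f$ with $b=2$. It gives $W$ with $\|W\|_\rho\le e^{-M}\le\varepsilon/4$ such that $F_{V_f+W}$ has no invariant circle of rotation number ω.

It remains to pass to a polynomial. The set of $V$ for which the circle exists is closed in $C^2$. Indeed, along a convergent sequence of potentials the solutions of (3.1) are uniformly bi-Lipschitz by Lemma 6, and a subsequence converges to a solution with the same rotation number. A sufficiently long Fourier partial sum of $V_f+W$ therefore has the required properties. ∎

### Theorem C

Write $f_0=\varphi\circ(\mathrm{id}+\omega)\circ\varphi^{-1}$, where φ is an analytic circle diffeomorphism. For each large $D$, let $\tilde f_D$ be the map given by Proposition 1, and put $f=\varphi\tilde f_D\varphi^{-1}$.

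By Lemma 2 and $|\omega-p/q|<1/Q$, we have $\tilde f_D^{\pm1}\to\mathrm{id}\pm\omega$ uniformly on $S_1$ as $D\to\infty$. Hence $f^{\pm1}\to f_0^{\pm1}$ uniformly on a fixed strip. Since $V_{f_0}=0$, it follows that $\|V_f\|_\rho\to0$ for some fixed $\rho>0$.

The map $f$ is $C_\varphi Q^{1/15}$-resonant, where $C_\varphi$ depends only on φ. For large $D$ it is therefore $\lfloor Q^{1/13}\rfloor$-resonant. Proposition 5, applied to $h+V_f$, gives $W$ with $\|W\|_\rho\to0$. The potentials $V_f+W$ are the required ones. ∎

### Corollary D

We use the analytic suspension theorem of Kuksin and Pöschel [KP], in the following form. Let $J$ be a compact interval. Suppose that real-analytic exact symplectic maps converge, uniformly on a complex neighbourhood of $\mathbb T\times J$, to the time-one map of an analytic Hamiltonian $P(y)$. Then, after shrinking $J$, they are eventually the time-one maps of real-analytic Hamiltonians $P_n(x,y,t)$ that are 1-periodic in $x$ and $t$ and converge to $P$ on a fixed complex neighbourhood.

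Take $P(y)=-\sqrt{1-y^2}$ near $y=\omega/\sqrt{1+\omega^2}$. Its time-one map is generated by $\sqrt{1+(x'-x)^2}$. Modify this function away from $x'-x=\omega$ to make it admissible. Theorem C and the suspension theorem give $P_n\to P$ whose time-one maps have no invariant circle of rotation number ω.

For $I$ in a narrow cone around $(\omega,1)$, let $N_n(\theta,I)$ be the solution near $|I|$ of
$$I_2/N+P_n(\theta_1,I_1/N,\theta_2)=0 .$$
By the implicit function theorem, $N_n$ is analytic and homogeneous of degree one in $I$. Moreover $H_n=N_n^2/2$ converges to $\frac12|I|^2$ on a complex neighbourhood of $\mathbb T^2\times U$, for $U$ small. In particular $\dot\theta_2>0$ on $\mathbb T^2\times U$ for large $n$.

Suppose $H_n$ has an invariant graph as in the statement. Its return map to $\theta_2=0$ is a circle homeomorphism with irrational rotation number ω, so it has a unique minimal set. The continuous first integral $N_n$ is therefore constant on the graph. By homogeneity we may rescale the graph into the level $N_n=1$.

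On this level the orbits, parametrized by $\theta_2$, are those of $P_n$. So the section $\theta_2=0$ of the graph is an invariant circle of rotation number ω for the time-one map of $P_n$. This is a contradiction. ∎

### Theorem E, (1) ⇒ (2)

Suppose that $\log Q\ge\delta q^{1/\alpha}$ for some $\delta>0$ and infinitely many triples $(p,q,Q)=(p_n,q_n,q_{n+1})$. Put $M=\lfloor Q^{1/13}\rfloor$, $\lambda=4/M$, and
$$f(x)=g_\lambda(qx)/q+p/q .$$
Here $f^q(x)-p=g_\lambda^q(qx)/q$ and $Z=\frac1{2q}\mathbb Z$. Since $q/M\to0$, the map $f$ is eventually $M$-resonant of type $p/q$.

We have $V_f'(x)=q^{-1}(g_\lambda+g_\lambda^{-1}-2\,\mathrm{id})(qx)$. By Lemma 2, the $k$-th Fourier coefficient of $g_\lambda+g_\lambda^{-1}-2\,\mathrm{id}$ has modulus at most $(C\lambda)^{|k|}$. So for $\rho<\delta/13$,
$$|V_f|_{\alpha,\rho}\le2\sum_{k\ge1}\big(C\lambda e^{\rho q^{1/\alpha}}\big)^k\longrightarrow0 .$$
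The polynomial $W$ of Proposition 5 satisfies $|W|_{\alpha,\rho}\le(2M^7+1)e^{\rho M^7-M^8}\to0$. Hence (1) fails. ∎

## 5. Persistence

We use the Lagrangian Newton step of Levi and Moser [LM], with Fourier series truncated at the denominators $q_n$. Write $u^\pm(\theta)=u(\theta\pm\omega)$ and
$$E_V(u)=u^+-2u+u^--V'\circ u .$$
If $u$ is a circle diffeomorphism with $E_V(u)=0$, then $u\circ(\mathrm{id}+\omega)\circ u^{-1}$ satisfies (3.1). In that case $F_V$ has an invariant circle of rotation number ω.

Call $u$ *$s$-good* if $u-\mathrm{id}$ is 1-periodic, real on $\mathbb R$ and holomorphic on $S_s$, and $\|u'-1\|_s\le\frac14$. An $s$-good map sends $S_s$ into $S_{2s}$.

**Lemma 7.** *Let $q=q_n$ and $1/q\le\delta<s$. Suppose that $u$ is $s$-good, $\|V'''\|_{2s}\le1$ and $\|E_V(u)\|_s\le\epsilon$. Then there is a real periodic $v$ with*
$$\|v\|_s+\|v'\|_{s-\delta}\le Cq^8\epsilon$$
*such that, if $u+v$ is $(s-\delta)$-good, then*
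$$\|E_V(u+v)\|_{s-\delta}\le Cq^8\epsilon\,(\epsilon+e^{-q\delta}).$$

*Proof.* Let Π denote truncation to the modes $|k|<q$. For $0<|k|<q$ we have $|e^{2\pi ik\omega}-1|\ge2/q$. So if ψ has mean zero, each of the equations $w^+-w=\Pi\psi$ and $w-w^-=\Pi\psi$ has a solution with $\|w\|_s\le q^2\|\psi\|_s$. Also
$$\|\psi-\Pi\psi\|_{s-\delta}\le Cqe^{-q\delta}\|\psi\|_s .$$

Put $l=u'$ and $E=E_V(u)$. The function $lE$ has mean zero, because
$$\int_0^1lE=-\int_0^1\Big(\tfrac12(u^+-u)^2+V\circ u\Big)'=0 .$$
Solve successively
$$\phi-\phi^-=-\Pi(lE),\qquad w^+-w=\Pi\big(\phi/(ll^+)\big),$$
choosing the additive constant in φ so that $\phi/(ll^+)$ has mean zero. Then $\|\phi\|_s\le Cq^2\epsilon$ and $\|w\|_s\le Cq^4\epsilon$. Put $v=lw$. Cauchy's estimate gives the first assertion.

With $a=ll^+(w^+-w)$, direct expansion gives
$$l\,\big(v^+-2v+v^--V''(u)v\big)=a-a^-+vE' .$$
On $S_{s-\delta}$ we have $a-a^-=-lE+O(q^3e^{-q\delta}\epsilon)$ and $|E'|\le q\epsilon$. The Taylor remainder of $V'(u+v)$ is at most $|v|^2/2$. These bounds give the second assertion. ∎

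**The iteration.** Let $t_j=(3/2)^jt_0$, where $t_0$ is at least a large absolute constant. Let $n_j$ be the largest $n$ with $\log q_n\le t_j/20$. Then the constant of Lemma 7 satisfies $Cq_{n_j}^8\le\frac14e^{t_j/2}$, and
$$t_j<20\log q_{n_j+1}.\tag{5.1}$$
Suppose we have widths $s_j>0$ and potentials $V_j$, with $V_j'\to V'$ uniformly on $\mathbb R$, such that
$$s_j-s_{j+1}\ge t_j/q_{n_j}\tag{5.2}$$
and
$$\|V_j'''\|_{2s_j}\le1,\qquad\|V_0'\|_{2s_0}\le e^{-t_0},\qquad\|V_{j+1}'-V_j'\|_{2s_{j+1}}\le\tfrac12e^{-t_{j+1}}.\tag{5.3}$$

Start from $u_0=\mathrm{id}$. Apply Lemma 7 with $q=q_{n_j}$ and $\delta=s_j-s_{j+1}$, and set $u_{j+1}=u_j+v_j$. We claim that
$$\|E_{V_j}(u_j)\|_{s_j}\le e^{-t_j},\qquad\|v_j\|_{s_j}+\|v_j'\|_{s_{j+1}}\le\tfrac14e^{-t_j/2}.\tag{5.4}$$
The first bound implies the second. Since $\sum e^{-t_j/2}\le1$, the map $u_{j+1}$ is then $s_{j+1}$-good. Its error for $V_j$ is at most $\frac14e^{t_j/2}\cdot2e^{-2t_j}=\frac12e^{-t_{j+1}}$. By (5.3), changing $V_j$ to $V_{j+1}$ adds at most the same amount. This proves (5.4) by induction.

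Therefore $u_j$ converges in $C^1(\mathbb R)$ to a circle diffeomorphism $u$ with $E_V(u)=0$.

**The analytic case.** Take $V_j=V$, with equality in (5.2). By (5.1), the numbers $t_j$ with $n_j=n$ have sum at most $60\log q_{n+1}$. Hence
$$\sum_j\frac{t_j}{q_{n_j}}\le60\sum_{n\ge n_0}\frac{\log q_{n+1}}{q_n}.\tag{5.5}$$

Let $B(\omega)<\infty$. Take $t_0$ to be an absolute constant and $s_0=60B(\omega)+1$, so that all $s_j\ge1$. If $\|V\|_{2s_0+C}\le1$ for a large absolute $C$, the decay of the Fourier coefficients gives (5.3). This proves the upper bound in Theorem B.

For a prescribed $\rho>0$, take instead $s_0=\rho/4$, and choose $t_0$ so large that the right side of (5.5) is less than $\rho/8$. Then (5.3) holds whenever $\|V\|_\rho$ is small. This recovers the known persistence part of Theorem A. ∎

**Theorem E, (2) ⇒ (1).** Constants may now depend on α and ρ. Put
$$s_j=\sigma t_j^{1-\alpha},\qquad N_j=(2t_j/\rho)^\alpha,\qquad\text{where }4\pi\sigma(2/\rho)^{\alpha-1}=\rho/8 .$$
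By (5.1) and (2), $t_j^\alpha/q_{n_j}\to0$ as $t_0\to\infty$, uniformly in $j$. We can therefore fix $t_0$ so that (5.2) holds.

Let $V_j$ be the truncation of $V$ to the modes $|k|\le N_j$. These modes satisfy $4\pi s_j|k|\le\frac\rho8|k|^{1/\alpha}$. It follows that
$$\|V_j'\|_{2s_j}+\|V_j'''\|_{2s_j}\le C|V|_{\alpha,\rho}$$
and
$$\|V_{j+1}'-V_j'\|_{2s_{j+1}}\le C|V|_{\alpha,\rho}\,e^{-\frac34\rho N_j^{1/\alpha}}=C|V|_{\alpha,\rho}\,e^{-t_{j+1}} .$$
So (5.3) holds when $|V|_{\alpha,\rho}$ is small, and the invariant circle exists.

Moreover, (5.4) and Cauchy's estimate give
$$\sup_{\mathbb R}|(u-\mathrm{id})^{(k)}|\le k!\sum_js_j^{-k}e^{-t_j/2}\le C^{k+1}(k!)^\alpha ,$$
so the conjugacy $u$ is itself Gevrey-α. ∎

## References

[Be] U. Bessi, *An analytic counterexample to the KAM theorem*, Ergodic Theory Dynam. Systems 20 (2000), 317–333.

[B1] A. Bounemoura, *Some remarks on the optimality of the Bruno–Rüssmann condition*, Bull. Soc. Math. France 147 (2019), 341–353; arXiv:1801.03343.

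[B2] A. Bounemoura, *Optimal linearization of vector fields on the torus in non-analytic Gevrey classes*, Ann. Inst. H. Poincaré C 39 (2022), 501–528.

[BF] A. Bounemoura, J. Féjoz, *KAM, α-Gevrey regularity and the α-Bruno–Rüssmann condition*, arXiv:1705.06909.

[F] G. Forni, *Analytic destruction of invariant circles*, Ergodic Theory Dynam. Systems 14 (1994), 267–298.

[G] G. Gentile, *Invariant curves for exact symplectic twist maps of the cylinder with Bryuno rotation numbers*, Nonlinearity 28 (2015).

[H] M. Herman, *Sur les courbes invariantes par les difféomorphismes de l'anneau*, Vol. 1, Astérisque 103–104 (1983).

[KP] S. Kuksin, J. Pöschel, *On the inclusion of analytic symplectic maps in analytic Hamiltonian flows and its applications*, Seminar on Dynamical Systems, Birkhäuser (1994), 96–116.

[LLW] Q. Li, Y. Liu, L. Wang, *Persistence of invariant graphs for twist maps under analytic perturbations*, arXiv:2608.05239.

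[LM] M. Levi, J. Moser, *A Lagrangian proof of the invariant curve theorem for twist mappings*, Proc. Sympos. Pure Math. 69 (2001).

[LV] O. Lehto, K. I. Virtanen, *Quasiconformal Mappings in the Plane*, Springer (1973).

[M] J. Mather, *Destruction of invariant circles*, Ergodic Theory Dynam. Systems 8* (1988), 199–214.

[R] H. Rüssmann, *Invariant tori in non-degenerate nearly integrable Hamiltonian systems*, Regul. Chaotic Dyn. 6 (2001), 119–204.

[W] L. Wang, *Destruction of invariant circles for Gevrey area-preserving twist maps*, arXiv:1403.0986.

[Y1] J.-C. Yoccoz, *Petits diviseurs en dimension 1*, Astérisque 231 (1995).

[Y2] J.-C. Yoccoz, *Analytic linearization of circle diffeomorphisms*, in Lecture Notes in Math. 1784, Springer (2002).
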